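\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definitions}[para]{Definitions}
\newtheorem{remark}[para]{Remark}
\theoremstyle{plain}
\newtheorem{question}[para]{Question}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\numberwithin{equation}{para}

\newcommand\HH{{\bf H}^2}
\newcommand\ZZ{{\bf Z}}
\newcommand\cE{{\mathcal E}}
\newcommand\dist{\operatorname{dist}}
\newcommand\conv{\operatorname{conv}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\title{Exotic $2$-complexes with surface fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite $2$-complex with the fundamental group $G$ of a closed surface $\Sigma$ is known to be homotopy equivalent to a wedge of $\Sigma$ with spheres, provided it has few relators in comparison with the genus. We show that the proviso cannot be removed, for any surface of negative Euler characteristic. The group rings of $G$, over $\ZZ$ and over every field, have indecomposable stably free modules of arbitrarily large rank, and these come from the second homotopy groups of explicit presentations of $G$. The proof represents elements and functionals of the module on a punctured hyperbolic plane, and finds a position of the punctures at which their convex envelopes can be made to touch in exactly one point.
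\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to settle a question about the homotopy types of $2$-complexes by means of a well-chosen base point in the hyperbolic plane.

Let $\Sigma$ be a closed aspherical surface and let $G=\pi_1(\Sigma)$. A finite connected $2$-complex $X$ with fundamental group $G$ is \emph{standard} if it is homotopy equivalent to $\Sigma\vee S^2\vee\dots\vee S^2$. A module $P$ over a group ring $\Lambda$ is \emph{stably free of rank $k$} if $P\oplus\Lambda^m\cong\Lambda^{k+m}$ for some $m$. The $\ZZ[G]$-module $\pi_2(X)$ is always stably free, and it is free when $X$ is standard. The problem we consider is the following.

\begin{question}\label{question}
Is every finite $2$-complex with fundamental group $G$ standard? Is every stably free module over $\ZZ[G]$, or over $K[G]$ for a field $K$, free?
\end{question}

For free groups the corresponding statements are true, by work of Cohn, Bass and Wall \cite{Co,Ba,Wa}. For the torus they follow from the freeness of projective modules over Laurent polynomial rings \cite{Sw}. The Klein bottle behaves differently: its group rings have non-free stably free modules \cite{Ar,St}, and Mannan \cite{Ma} found a non-standard presentation complex.

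When $\chi(\Sigma)<0$, the known results are positive but partial. Avramidi \cite{Av} used a division algorithm to show that certain complexes are standard when the genus is large. Avramidi and Delzant \cite{AD} proved that if $G$ acts on a $1$-hyperbolic space with displacement greater than $100\log_2((n+1)!)$, then every $n$-generated ideal of $K[G]$ is free, and every presentation complex of $G$ with at most $n$ relators is standard. For a fixed surface this covers only boundedly many $n$. We know of no earlier example of a non-standard complex, or of a non-free projective module, for any of these groups.

Our main result answers both parts of Question \ref{question} negatively, for every such surface.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed surface, orientable or not, with $\chi(\Sigma)<0$, and let $G=\pi_1(\Sigma)$. Let $e\ge3$ and $k=|\chi(\Sigma)|\,e+1$. There is a finite $2$-complex $X$ with $\pi_1(X)\cong G$ and $\chi(X)=\chi(\Sigma)+k$ such that, for $R=\ZZ$ and for every field $R$, the $R[G]$-module $R\otimes\pi_2(X)$ is stably free of rank $k$, directly indecomposable, and isomorphic to a left ideal. In particular this module is not free, and $X$ is not standard.
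\end{theorem}

Homotopically distinct finite $2$-complexes with the same group and Euler characteristic go back to Dunwoody \cite{Du} and Metzler \cite{Me}. Nicholson \cite{Ni} constructed them at any prescribed distance above the minimal Euler characteristic, with a group depending on that distance. Theorem \ref{main} produces them at infinitely many Euler characteristics for a single group, for instance that of the surface of genus two.

The modules arise as follows. Remove a point from $\Sigma$, and take a local system on the complement whose monodromy about the puncture differs from the identity by a map of rank one. Lift it to the universal cover of $\Sigma$, and let $P$ be the first homology of the punctured plane, modulo small loops about the punctures. Under a mild generation hypothesis we will prove:

\begin{theorem}\label{injective}
Every non-zero $K[G]$-homomorphism $P\to K[G]$ is injective.
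\end{theorem}

A free module of rank at least two does not have this property. The precise statement is Theorem \ref{injective again}.

The strategy has a parallel in the work of Guzman \cite{Gu}, following Culler and Shalen \cite{CS}, on hyperbolic $3$-manifolds with $k$-free fundamental group. There, each point of hyperbolic space is assigned the smallest rank of a subgroup enveloping its short loops. A point with good properties is not constructed. One supposes that every point is bad, and combines convexity with a displacement estimate to reach a global contradiction. Here the moving point is the puncture, and the analogue of the minimum enveloping rank is the \emph{minimum enveloping radius} of an element or functional of $P$. If every position of the puncture were bad, a sum of two such radii could be decreased at a definite rate forever. This descent takes the place of the nerve and the tree of \cite{Gu}, and no theorem of \cite{Gu} or \cite{CS} is used.

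Two ideas are borrowed. Building non-free projective modules from matrices that violate a relation in rank one is modeled on the Calogero--Moser description of the ideals of the Weyl algebra \cite{BW}. The use of extreme points and large displacement to prevent cancellation in a group ring is due to Delzant \cite{De} and is developed in \cite{AD}.

Section \ref{prelim} collects the hyperbolic geometry. Section \ref{cycles} defines $P$ and shows that a functional is non-zero on an element when their carriers touch at a single essential puncture. Section \ref{point} finds the good point and proves Theorem \ref{injective}. Section \ref{presentations} gives the presentations and proves Theorem \ref{main}.

\section{Lemmas and Preliminaries}\label{prelim}

From now on $\Sigma$ is a closed surface with $\chi(\Sigma)<0$. Define $\ell>0$, $\theta\in(0,\pi/2)$ and $\kappa$ by
\[
\cosh\ell=\frac{1+\sqrt5}{2},\qquad \cos\theta=\tanh\ell,\qquad \kappa=\cos2\theta=\sqrt5-2 .
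\]
It will be important that $\kappa>0$. We write $\conv S$ for the convex hull of $S\subset\HH$. Balls are closed unless otherwise stated.

\begin{lemma}\label{metric}
We may write $\Sigma=\HH/G$ in such a way that every non-trivial element of $G$ moves every point of $\HH$ a distance at least $2\ell$.
\end{lemma}

\begin{proof}
The regular right-angled pentagon has side length $\ell$ and area $\pi/2$. Let $W$ be its reflection group. Send the five generators, in cyclic order, to the elements $\alpha,\beta,\alpha,\beta,\alpha+\beta$ of $(\ZZ/2)^2=\la\alpha,\beta\ra$. This homomorphism is injective on vertex stabilizers, so its kernel $W_0$ acts freely. The surface $N=\HH/W_0$ has area $2\pi$, so it is the connected sum of a torus and a projective plane.

Unwinding the torus gives non-orientable covers of $N$ of every degree. The orientable double cover of $N$ has genus two, and is covered by every orientable surface of higher genus. Thus $\Sigma$ covers $N$, and it suffices to prove the estimate for $W_0$.

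Call the lines of the tiling \emph{walls}. Each wall has a $W$-invariant type in $\ZZ/5$, and two walls can cross only if their types are adjacent. Disjoint walls are at distance at least $\ell$. Indeed, a point at distance less than $\ell$ from a wall $L$ lies in a pentagon with a side on $L$, and it misses the two sides of that pentagon whose lines are disjoint from $L$.

Let $1\ne\gamma\in W_0$ have axis $A$ and translation length $\tau$. The walls of any three consecutive types cut $\HH$ into bounded regions, each made of four pentagons. So the types of the walls that $A$ crosses transversely are not contained in a set $\{i,i+1\}$, and hence they include two distinct non-adjacent types. The walls of these two types are pairwise disjoint, and $A$ crosses at least two of them in each period. Therefore $\tau\ge2\ell$, and $\gamma$ moves every point at least $\tau$.
\end{proof}

We fix such an action of $G$.

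\begin{lemma}\label{sector}
Let $S$ be a subset of a $G$-orbit contained in a ball $B$ of radius $\rho>0$. Let $x\in S\cap\partial B$, and let $v$ be the unit vector at $x$ pointing to the center of $B$. Then $\conv S$ lies in the closed sector with apex $x$, axis $v$ and half-angle $\theta$.
\end{lemma}

\begin{proof}
Let $x'\in S-\{x\}$, let $L=\dist(x,x')\ge2\ell$, and let $\psi$ be the angle between $v$ and the segment $[x,x']$. Since $x'\in B$, the law of cosines gives
\[
\cosh\rho\ \ge\ \cosh\rho\cosh L-\sinh\rho\sinh L\cos\psi .
\]
Hence $\cos\psi\ge\coth\rho\,\tanh(L/2)\ge\tanh\ell$, that is, $\psi\le\theta$. The sector is convex.
\end{proof}

\begin{lemma}\label{push}
Fix $p_0\in\HH$. There are $G$-equivariant homeomorphisms $h_p:\HH\to\HH$, for $p\in\HH$, such that $h_p(p_0)=p$ and
\[
\delta(p,q):=\sup_{x\in\HH}\dist(h_p(x),h_q(x))
\]
tends to $0$ as $q\to p$.
\end{lemma}

\begin{proof}
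Choose a smooth function $b$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[\ell/2,\infty)$. For a tangent vector $\xi$ at a point $q$, let $V_\xi$ be the $G$-invariant vector field whose value at a point $x$ with $\dist(q,x)<\ell$ is $b(\dist(q,x))$ times the parallel transport of $\xi$ along $[q,x]$, and which vanishes outside the translates of this open ball. These translates are disjoint by Lemma \ref{metric}.

Let $c_p:[0,1]\to\HH$ be the geodesic from $p_0$ to $p$, and let $h_p$ be the time-one map of the time-dependent field $V_{c_p'(t)}$. Then $c_p$ is an integral curve, so $h_p(p_0)=p$. The point $h_p(x)$ depends continuously on $(p,x)$. The convergence is uniform in $x$ by equivariance and cocompactness.
\end{proof}

\section{Twisted cycles and Contractibility Arguments}\label{cycles}

\begin{para}\label{setup}
Give $\Sigma$ a cell structure with one vertex, $r=2-\chi(\Sigma)$ edges and one $2$-cell. This gives a free group $F$ with basis $\mathcal A$ of size $r$, and a word $w$ with $G=F/\la\!\la w\ra\!\ra$. The lifted $1$-skeleton $\Gamma\subset\HH$ is the Cayley graph of $G$. Choose $p_0$ in the interior of a lifted $2$-cell. Then $\HH-Gp_0$ deformation retracts equivariantly onto $\Gamma$, each punctured cell retracting to its boundary.

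Let $K$ be a field, let $\Lambda=K[G]$, and let $E$ be a finite-dimensional left $K[F]$-module satisfying two conditions:
\begin{itemize}
\item[(E1)] the endomorphism $w-1$ of $E$ has rank one;
\item[(E2)] its image generates $E$ as a $K[F]$-module.
\end{itemize}
Let $\cE$ be the $G$-equivariant local system on $\Gamma$ with fiber $E$ at each vertex, in which transport along the edge from $g$ to $gs$, for $s\in\mathcal A$, takes $s\eta$ to $\eta$. Extend it to $\HH-Gp_0$ by the retraction. The cellular chain complex of $\Gamma$ with coefficients in $\cE$ is
\begin{equation}\label{complex}
C_1=\bigoplus_{s\in\mathcal A}\Lambda\otimes_KE\ \xrightarrow{\ \partial\ }\ C_0=\Lambda\otimes_KE,
\qquad \partial[s,\eta]=s\otimes\eta-1\otimes s\eta .
\end{equation}
Here $[s,\eta]$ denotes $1\otimes\eta$ in the summand indexed by $s$, and $G$ acts on the left factors only. The cokernel of $\partial$ is the space of coinvariants of $\la\!\la w\ra\!\ra$ in $E$. So (E2) says exactly that $\partial$ is onto.

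By (E1), the monodromy about each puncture has a fixed subspace of codimension one. A small circle about the puncture, with a coefficient in this subspace, is a cycle. Let $P_0$ be the span of the classes of all these cycles, and set
\[
P=H_1(\HH-Gp_0;\cE)/P_0 .
\]
This is a left $\Lambda$-module.
\end{para}

\begin{definitions}
For $p\in\HH$ we use $h_p$ to transport $\cE$ to $\HH-Gp$, and we call the points of $Gp$ the \emph{punctures at $p$}. For an open set $V\subset\HH$, write $V^\circ=V-Gp$, and let $P_p(V)$ be the image of $H_1(V^\circ;\cE)$ in $P$. This subspace increases with $V$, and
\begin{equation}\label{transport}
P_p(\gamma V)=\gamma P_p(V)\quad(\gamma\in G),\qquad P_q(V)=P_p(h_ph_q^{-1}V).
\end{equation}
\end{definitions}

\begin{lemma}\label{contract}
Fix $p\in\HH$.
\begin{enumerate}
\item If $V_1\subset V_2$ are bounded, connected, simply connected open sets containing the same punctures, then $P_p(V_1)=P_p(V_2)$. This subspace is zero if they contain at most one puncture.
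\item If $D_1\subset D_2$ are non-empty compact connected sets containing the same punctures, $D_2$ is convex, and $\HH-D_1$ is connected, then $P_p(\HH-D_1)=P_p(\HH-D_2)$. This subspace is all of $P$ if they contain at most one puncture.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a closed disk $\Delta\subset V_1$ with these punctures in its interior. Both $V_1^\circ$ and $V_2^\circ$ deformation retract onto the punctured disk. If there is no puncture its first homology vanishes. If there is one, its first homology maps into $P_0$.

(2) Let $O$ be an open convex neighborhood of $D_2$ containing no further punctures. Then $O-D_2\subset O-D_1$ are open annuli without punctures, and the inclusion is a homotopy equivalence. By excision, $(\HH-D_2)^\circ\to(\HH-D_1)^\circ$ induces an isomorphism on homology with coefficients in $\cE$. If there is at most one puncture in $D_2$, apply this with a single point in place of $D_1$, choosing the puncture if there is one. Every class in $P$ has a representative missing that point.
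\end{proof}

\begin{definitions}\label{carry}
For the rest of this section and the next, fix a non-zero element $y\in P$ and a non-zero $\Lambda$-homomorphism $\tilde f:P\to\Lambda$. Let $f:P\to K$ be the coefficient of the identity in $\tilde f$. Then
\begin{equation}\label{coefficient}
\tilde f(y')=\sum_{\gamma\in G}f(\gamma y')\,\gamma^{-1}\qquad(y'\in P),
\end{equation}
so $f\ne0$. Let $D\subset\HH$ be a non-empty compact convex set. We say that
\begin{itemize}
\item $D$ \emph{carries $y$ at $p$} if $y\in P_p(V)$ for every open set $V\supset D$;
\item $D$ \emph{carries $f$ at $p$} if $f$ vanishes on $P_p(\HH-D)$.
\end{itemize}
Both properties pass to larger compact convex sets. A finite set $S\subset Gp$ is \emph{saturated} if $S=Gp\cap\conv S$. If $S$ is saturated and $x$ is an extreme point of $\conv S$, then $S-\{x\}$ is saturated.
\end{definitions}

\begin{lemma}\label{carriers}
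Let $z$ denote either $y$ or $f$.
\begin{enumerate}
\item If $D$ carries $z$ at $p$, then the closed $\delta(p,q)$-neighborhood of $D$ carries $z$ at $q$.
\item For each $p$, some ball carries $z$ at $p$.
\item If $D$ carries $z$ at $p$, then $S=D\cap Gp$ has at least two points, and $\conv S$ carries $z$ at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The neighborhood contains $h_qh_p^{-1}(D)$, so this follows from (\ref{transport}).

(2) The class $y$ is represented by a cycle with compact support. For $f$, note that $\partial$ in (\ref{complex}) maps onto a free module. Hence $H_1(\Gamma;\cE)$ is a direct summand of the finitely generated free module $C_1$, and the composition $H_1(\Gamma;\cE)\to P\to\Lambda$ extends to a homomorphism $C_1\to\Lambda$. Its identity coefficient is a cochain supported on finitely many edges. Since $h_p$ and the retraction onto $\Gamma$ move points a bounded distance, any cycle outside a sufficiently large ball is homologous to a cellular cycle that avoids these edges. So $f$ vanishes on it.

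(3) For $z=y$, apply Lemma \ref{contract}(1) to small open convex neighborhoods of $\conv S$ and $D$. For $z=f$, apply Lemma \ref{contract}(2) to $\conv S\subset D$. The last sentences of the two parts of that lemma show that $S$ has at least two points, because $y$ and $f$ are non-zero.
\end{proof}

The next proposition is where the rank-one condition (E1) is used.

\begin{proposition}\label{touch}
Let $S,S'\subset Gp$ be saturated sets such that $\conv S$ carries $y$ and $\conv S'$ carries $f$ at $p$. Suppose that
\begin{enumerate}
\item $\conv S\cap\conv S'=\{x\}$, where $x$ is an extreme point of both sets;
\item $\conv(S-\{x\})$ does not carry $y$, and $\conv(S'-\{x\})$ does not carry $f$.
\end{enumerate}
Then $f(y)\ne0$.
\end{proposition}

\begin{proof}
Put $D=\conv(S-\{x\})$ and $D'=\conv(S'-\{x\})$. These sets are non-empty by Lemma \ref{carriers}(3), and neither contains $x$. Let $\sigma$ be the shortest segment from $x$ to $D'$. It lies in $\conv S'$, so it meets $\conv S$ only at $x$, and its interior contains no puncture.

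Let $U'=\HH-D'$. Let $U$ be an open convex neighborhood of $\conv S$, so small that it contains no further punctures and lies in $U'$.

Choose a side of $\sigma$, and let $E_\sigma$ be the space of parallel sections of $\cE$ over the interior of $\sigma$. For $V=U$ or $V=U'$, the set $\sigma\cap V^\circ$ is a properly embedded open arc in $V^\circ$. Algebraic intersection with this arc gives an exact sequence
\[
H_1(V^\circ-\sigma;\cE)\longrightarrow H_1(V^\circ;\cE)\xrightarrow{\ \phi\ }E_\sigma ,
\]
and these sequences are compatible with the inclusion $U\subset U'$. By (E1), the fixed subspace of the monodromy about $x$ is the kernel of a linear form $\zeta$ on $E_\sigma$. Each vector in $\ker\zeta$ is the value of $\phi$ on a small circle about $x$, and the class of that circle lies in $P_0$. Subtracting such a circle, we obtain:
\begin{equation}\label{slit}
\text{if $\omega\in H_1(V^\circ;\cE)$ and $\zeta\phi(\omega)=0$, then the image of $\omega$ lies in $P_p(V-\sigma)$.}
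\end{equation}

First take $V=U'$. The sets $D'\cup\sigma\subset\conv S'$ contain the same punctures, so Lemma \ref{contract}(2) gives $P_p(U'-\sigma)=P_p(\HH-\conv S')$. The functional $f$ vanishes on this subspace. By (\ref{slit}), the functional induced by $f$ on $H_1(U'^\circ;\cE)$ is therefore $\lambda\,\zeta\phi$ for some $\lambda\in K$. Since $D'$ does not carry $f$, we have $\lambda\ne0$.

Now take $V=U$, and represent $y$ by $\omega\in H_1(U^\circ;\cE)$. The set $U-\sigma$ is an open disk slit from its boundary, so it is simply connected. It contains $D$, and its punctures are exactly the points of $S-\{x\}$. If $\zeta\phi(\omega)=0$, then (\ref{slit}) and Lemma \ref{contract}(1) show that $D$ carries $y$, contrary to (2). Thus $f(y)=\lambda\,\zeta\phi(\omega)\ne0$.
\end{proof}

\section{Theorem and the choice of a point}\label{point}

\begin{definitions}\label{envelope}
For $z=y$ or $z=f$, the \emph{minimum enveloping radius} $\rho_z(p)$ is the least radius of a ball carrying $z$ at $p$.

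This least value exists. By Lemma \ref{carriers}(3), a ball carrying $z$ may be replaced by the smallest ball containing the same punctures, and up to the action of $G$ there are only finitely many subsets of $Gp$ of bounded diameter. By Lemma \ref{carriers}(1) we have $|\rho_z(p)-\rho_z(q)|\le\delta(p,q)$. So $\rho_z$ is a continuous positive function on $\HH$.

An \emph{envelope} of $z$ at $p$ is a pair $(B,S)$, where $B$ is a ball of radius $\rho_z(p)$, and $S$ is minimal among the saturated subsets of $B\cap Gp$ whose convex hulls carry $z$. Envelopes exist by Lemma \ref{carriers}(3). The set $S\cap\partial B$ is non-empty, since the radius is least possible. Each $x\in S\cap\partial B$ is an extreme point of $\conv S$, and by minimality $\conv(S-\{x\})$ does not carry $z$.

Write such a point as $x=gp$, and let $v_x$ be the unit vector at $x$ pointing to the center of $B$. The vector $g^{-1}v_x\in T_p\HH$ is called a \emph{direction} of the envelope.
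\end{definitions}

\begin{theorem}\label{good}
There is a point $p\in\HH$ such that any envelopes of $y$ and $f$ at $p$ have directions $v$ and $v'$, respectively, making an angle greater than $2\theta$.
\end{theorem}

\begin{proof}
Suppose that every point fails to have this property. The function
\[
\Psi(q)=\rho_y(q)+\rho_f(q)+\frac\kappa2\dist(q,p_0)
\]
is continuous and tends to infinity with $q$, so it has a minimum at some point $p$. By assumption there are envelopes $(B,S)$ of $y$ and $(B',S')$ of $f$ at $p$ whose sets of directions $\mathcal V$ and $\mathcal V'$ satisfy
\[
\la v,v'\ra\ge\cos2\theta=\kappa\qquad\text{for all }v\in\mathcal V,\ v'\in\mathcal V'.
\]

Let $\bar v$ and $\bar v'$ be the points nearest the origin in the Euclidean convex hulls of $\mathcal V$ and $\mathcal V'$. For $v\in\mathcal V$ we have $\la v,\bar v\ra\ge0$ and $\la v,\bar v'\ra\ge\kappa$, and the symmetric inequalities hold for $\mathcal V'$. So $\bar v+\bar v'$ is non-zero and has length at most $2$, and the unit vector $\xi$ in its direction satisfies
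\[
\la v,\xi\ra\ge\kappa/2\qquad\text{for all }v\in\mathcal V\cup\mathcal V'.
\]

Let $q_t=\exp_p(t\xi)$ and $S_t=\{gq_t:gp\in S\}$. If $gp\in S\cap\partial B$, then the distance from $gq_t$ to the center of $B$ has derivative at most $-\kappa/2$ at $t=0$. The other points of the finite set $S$ are interior to $B$. Hence for small $t>0$ the set $S_t$ lies in a ball $B_t$ of radius $\rho_y(p)-\kappa t/3$.

By Lemma \ref{carriers}(1), the closed $\delta(p,q_t)$-neighborhood of $\conv S$ carries $y$ at $q_t$. Since $S$ is saturated, $Gp-S$ is at positive distance from $\conv S$. So for small $t$, every point of $Gq_t$ in this neighborhood belongs to $S_t$. By Lemma \ref{carriers}(3), the ball $B_t$ carries $y$ at $q_t$. Thus
\[
\rho_y(q_t)\le\rho_y(p)-\kappa t/3,
\]
and the same argument applies to $f$. It follows that
\[
\Psi(q_t)\le\Psi(p)-\frac{2\kappa t}{3}+\frac{\kappa t}{2}<\Psi(p),
\]
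which is a contradiction.
\end{proof}

We can now state Theorem \ref{injective} in its precise form and prove it.

\begin{theorem}\label{injective again}
Let $\Sigma$ be a closed surface with $\chi(\Sigma)<0$, let $K$ be a field, and let $E$ and $P$ be as in \ref{setup}, with $E$ satisfying {\rm(E1)} and {\rm(E2)}. Then every non-zero $K[G]$-homomorphism $P\to K[G]$ is injective.
\end{theorem}

\begin{proof}
Let $y$ and $\tilde f$ be as in \ref{carry}. We must show that $\tilde f(y)\ne0$.

Choose $p$ by Theorem \ref{good}, and choose envelopes $(B,S)$ of $y$ and $(B',S')$ of $f$ at $p$. There are points $x=gp\in S\cap\partial B$ and $x'=g'p\in S'\cap\partial B'$ whose directions $v$ and $v'$ make an angle greater than $2\theta$. Set $\gamma=g'g^{-1}$. By (\ref{transport}), the pair $(\gamma B,\gamma S)$ is an envelope of $\gamma y$, and $\gamma x=x'$.

By Lemma \ref{sector}, the sets $\conv(\gamma S)$ and $\conv S'$ lie in the sectors of half-angle $\theta$ at $x'$ with axes $g'v$ and $g'v'$. These sectors meet only at $x'$. So Proposition \ref{touch} applies to $\gamma y$ and $f$, and gives $f(\gamma y)\ne0$. By (\ref{coefficient}), we have $\tilde f(y)\ne0$.
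\end{proof}

\begin{remark}
The simplest case is $w=x_1^2\cdots x_r^2$ with $r\ge3$ and $E=K$, where $x_i$ acts by a scalar $c_i\in K^*$ and $(c_1\cdots c_r)^2\ne1$. Then $P_0=0$, and $P$ is the kernel of the surjection $K[G]^r\to K[G]$ given by $(x_1-c_1,\dots,x_r-c_r)$. It is stably free of rank $r-1\ge2$ and is not free. This example is unavailable over $\ZZ$ and for orientable surfaces, which is why we use matrices below.
\end{remark}

\section{Presentations and the Theorem for $2$-complexes}\label{presentations}

\begin{para}\label{action}
Write $[a,b]=aba^{-1}b^{-1}$. Since $\chi(\Sigma)<0$, we may take the relator of $G$ to be
\[
w=u\,[c,d],\qquad
u=\begin{cases}[a_1,b_1]\cdots[a_n,b_n]&\text{if $\Sigma$ is orientable,}\\
x_1^2\cdots x_n^2&\text{otherwise,}\end{cases}
\]
with $n\ge1$. Fix $e\ge3$, and let $T$ be the free group on $t_1,\dots,t_e$, with indices read modulo $e$. Define $\Phi:F\to\operatorname{Aut}(T)$ on the basis $\mathcal A$ as follows, fixing every $t_j$ that is not mentioned:
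\begin{itemize}
\item $\Phi(c)$ sends $t_j\mapsto t_{j+1}$ for all $j$;
\item in the orientable case, $\Phi(a_1)$ sends $t_2\mapsto t_2t_3$, and $\Phi(b_1)$ sends $t_1\mapsto t_1t_2$;
\item in the non-orientable case, $\Phi(x_1)$ sends $t_1\mapsto t_1t_2$ and interchanges $t_2$ and $t_3$;
\item all other generators, including $d$, act trivially.
\end{itemize}
A direct calculation shows that $\Phi(w)=\Phi(u)$ fixes $t_2,\dots,t_e$ and sends $t_1$ to $t_1m$. Here $m=t_2t_3t_2^{-1}$ in the orientable case, and $m=t_2t_3$ otherwise.

Let $X$ be the $2$-complex of the presentation with generators $\mathcal A\cup\{t_1,\dots,t_e\}$ and relations
\begin{equation}\label{presentation}
w=1,\qquad s\,t_js^{-1}=\Phi(s)(t_j)\quad(s\in\mathcal A-\{d\},\ 1\le j\le e),\qquad d\,t_ed^{-1}=t_e .
\end{equation}
It contains $\Sigma$ as a subcomplex. It has $r+e$ edges and $(r-1)e+2$ two-cells, so
\[
\chi(X)=\chi(\Sigma)+k,\qquad k=(r-2)e+1=|\chi(\Sigma)|\,e+1 .
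\]
\end{para}

\begin{proposition}\label{group}
The inclusion $\Sigma\subset X$ induces an isomorphism of fundamental groups, and each $t_j$ is trivial in $\pi_1(X)$.
\end{proposition}

\begin{proof}
We work in $\pi_1(X)$. The word $u$ does not involve $d$, so $u\,t_ju^{-1}=\Phi(u)(t_j)$ for all $j$. Since $[c,d]=u^{-1}$, the element $[c,d]$ commutes with $t_2,\dots,t_e$. If $j\ge2$ and $d$ commutes with $t_j$, then
\[
t_j=[c,d]\,t_j\,[c,d]^{-1}=c\,(d\,t_{j-1}d^{-1})\,c^{-1},
\]
so $d$ commutes with $t_{j-1}$. Starting from $j=e$, we find that $d$ commutes with every $t_j$.

As $c$ permutes the $t_j$, it follows that $[c,d]$, and hence $u$, commutes with $t_1$. Thus $m=1$. In the orientable case this gives $t_3=1$. In the non-orientable case it gives $t_2t_3=1$; conjugating by $c^{-1}$ gives $t_1t_2=1$, and then conjugating by $x_1^{-1}$ gives $t_1=1$. In both cases conjugation by $c$ now kills all the $t_j$. Once they are deleted, only the relation $w=1$ remains.
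\end{proof}

\begin{proposition}\label{pi2}
The $\ZZ[G]$-module $\pi_2(X)$ is stably free of rank $k$. For every field $K$, the $K[F]$-module $E=K\otimes T^{\rm ab}$ satisfies {\rm(E1)} and {\rm(E2)}, and $K\otimes\pi_2(X)$ is isomorphic to the associated module $P$ of \ref{setup}.
\end{proposition}

\begin{proof}
Form the complex (\ref{complex}) over $\ZZ[G]$, with $T^{\rm ab}$ in place of $E$. Let
\[
\mathrm{pr}:C_1\to\bigoplus_{j=1}^{e-1}\ZZ[G]\,[d,t_j]
\]
be the coordinate projection, and let $C_1'$ be its kernel. The basis elements $[s,t_j]$ of $C_1'$ correspond to the relations in (\ref{presentation}) other than $w=1$.

By Proposition \ref{group}, the preimage of $\Sigma$ in the universal cover $\widetilde X$ is the plane $\widetilde\Sigma$. Since the $t_j$ are trivial in $G$, the $2$-cell corresponding to $[s,t_j]$ has boundary $s\otimes t_j-1\otimes st_j$ modulo $\widetilde\Sigma$. Hence the cellular chain complex of $(\widetilde X,\widetilde\Sigma)$ is $\partial:C_1'\to C_0$, placed in degrees $2$ and $1$. As $\widetilde X$ is simply connected and $\widetilde\Sigma$ is contractible, we obtain an exact sequence
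\begin{equation}\label{exact}
0\to\pi_2(X)\to C_1'\xrightarrow{\ \partial\ }C_0\to0 .
\end{equation}
The modules $C_1'$ and $C_0$ are free of ranks $(r-1)e+1$ and $e$. So the sequence splits, and $\pi_2(X)$ is stably free of rank $k$.

Now tensor with $K$, keeping the same notation. The sequence (\ref{exact}) remains exact, so $\partial$ is onto, which is (E2). The endomorphism $w-1$ of $E$ kills $t_2,\dots,t_e$ and sends $t_1$ to $t_3$ or to $t_2+t_3$. This gives (E1), with fixed subspace spanned by $t_2,\dots,t_e$.

Extend the symbol $[s,\eta]$ from generators to all elements of $F$ by the rules
\[
[gg',\eta]=[g,g'\eta]+g\,[g',\eta],\qquad [s^{-1},\eta]=-s^{-1}[s,s^{-1}\eta].
\]
Then $[g,\eta]$ is the chain that runs along the path spelling $g$ with parallel coefficients, ending at $\eta$. In particular $P_0\subset H_1(\Gamma;\cE)$ is generated by the $e-1$ cycles $[w,t_j]$ with $2\le j\le e$.

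The letter $d$ occurs twice in $w=ucdc^{-1}d^{-1}$, and $d$ acts trivially on $E$. So the component of $[w,t_j]$ in the summand indexed by $d$ is
\[
uc\,[d,t_{j-1}]-[d,t_j].
\]
The images of these $e-1$ cycles under $\mathrm{pr}$ therefore form a triangular system whose diagonal entries equal the unit $uc$. Thus $\mathrm{pr}$ maps $P_0$ isomorphically onto its target, and
\[
H_1(\Gamma;\cE)=P_0\oplus\big(H_1(\Gamma;\cE)\cap C_1'\big).
\]
By (\ref{exact}), the second summand is $K\otimes\pi_2(X)$. It is isomorphic to $H_1(\Gamma;\cE)/P_0=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the complex $X$ of \ref{action}, and put $Q=R\otimes\pi_2(X)$. By Propositions \ref{group} and \ref{pi2}, the complex has the required fundamental group and Euler characteristic, and $Q$ is stably free of rank $k\ge4$.

Every non-zero homomorphism $Q\to R[G]$ is injective. When $R$ is a field, this is Theorem \ref{injective again}. When $R=\ZZ$, it follows from the case of the rational field, because $Q$ and $\ZZ[G]$ are torsion-free abelian groups.

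A non-zero projective module has a non-zero homomorphism to the ring. Applied to $Q$, this shows that $Q$ is isomorphic to a left ideal. If $Q=Q'\oplus Q''$ with $Q'\ne0$, then a non-zero homomorphism $Q'\to R[G]$, extended by zero on $Q''$, must be injective, so $Q''=0$. Thus $Q$ is indecomposable. A free module that is stably free of rank $k\ge4$ is decomposable, so $Q$ is not free.

Finally, the second homotopy group of $\Sigma\vee S^2\vee\dots\vee S^2$ is a free $\ZZ[G]$-module, and freeness is unaffected by an automorphism of $G$. Hence $X$ is not standard.
\end{proof}

\end{document}
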